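\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{The efficient construction of Fourier transforms on arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{65T50, 20C40, 68Q25, 68W30}
\keywords{Fast Fourier transform, irreducible representation, twisted group algebra, matrix multiplication}

\begin{abstract}
We give a randomized algorithm that starts from generators of any finite group $G$ and constructs its irreducible representations, together with a program for its Fourier transform, in time $O(|G|^{\varepsilon}\sum_\rho d_\rho^{\,\omega})\le O(|G|^{\omega/2+\varepsilon})$. Here the $d_\rho$ are the character degrees and $\omega$ is the exponent of matrix multiplication. This answers a question of Umans. For every finite group, we show that $\sum_\rho d_\rho^{\,\omega}$ is, up to a factor $|G|^{o(1)}$, the exact complexity of convolution and of the Fourier transform in generic bases. We also show that every finite group has an $O(|G|\log^c|G|)$ transform if matrices can be multiplied in quasi-linear time.
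\end{abstract}

\maketitle

\section{Introduction}\label{in}

This paper concerns the cost of Fourier analysis on a finite group about which nothing is known in advance. A Fourier transform on $G$ carries the group algebra, written in the basis of group elements, to a direct sum of matrix algebras, one for each irreducible representation. It turns convolution into matrix multiplication and block-diagonalizes every Cayley graph of $G$. Direct evaluation takes about $|G|^2$ operations, and it presupposes that the representations have already been found.

The model for all faster methods is the algorithm of Cooley and Tukey for cyclic groups \cite{CT}. A standing conjecture, recalled by Maslen, Rockmore and Wolff \cite{MRW}, is that every finite group has a transform computable in $O(|G|\log^c|G|)$ operations. Bounds of this form hold for supersolvable groups \cite{Baum} and symmetric groups \cite{Clausen,Maslen}, and \cite{MRW} obtains them for the Brauer, Birman--Murakami--Wenzl and Temperley--Lieb algebras. Results for wider classes involve the exponent $\omega$ of matrix multiplication. The bound $O(|G|^{\omega/2+\varepsilon})$ is due to Beth for solvable groups \cite{Beth}, to Hsu and Umans for groups of Lie type \cite{HU}, and to Umans for all finite groups \cite{Umans}. It holds for any choice of bases in the representations.

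Umans's theorem says that a short program exists, but not how to find it. He asks \cite[\S4]{Umans} whether a uniform algorithm, which would have to compute the irreducible representations from generators, can reach the same exponent. He also asks whether the dependence on $\omega$ can be removed or is necessary. Representations can be constructed in polynomial time \cite{BR}, and there are faster constructions for supersolvable and solvable groups \cite{BC,CM}. For an arbitrary group one can apply the methods of Eberly and Giesbrecht \cite{EG} to the regular representation, but this means multiplying matrices of size $|G|$. We know of no earlier general construction that runs even in time $O(|G|^2)$.

We answer the first question, and we answer the second for arbitrary bases, which is the default setting of \cite{Umans}. Put
$$D_\tau(G)=\sum_\rho d_\rho^{\,\tau},$$
the sum being over the irreducible representations. For $\tau\ge2$ we have $|G|\le D_\tau(G)\le|G|^{\tau/2}$. A field $\kk$ is \emph{admissible} for $G$ if $\kk=\C$, or if $\kk$ is finite with $|\kk|\equiv1\pmod{|G|}$ and $|\kk|\ge200|G|^3$. Over $\C$ we assume exact arithmetic and exact roots of polynomials. Over finite fields we assume no oracle beyond the group operation. Section~\ref{model} gives the details. A factor $|G|^{o(1)}$ means one that is at most $c_\varepsilon|G|^\varepsilon$ for every $\varepsilon>0$, with $c_\varepsilon$ independent of $G$.

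\begin{theorem}\label{main}
Let $\kk$ be admissible for $G$, and suppose that $m\times m$ matrices over $\kk$ are multiplied in $O(m^\tau)$ operations, where $2<\tau\le3$. Given generators of $G$, a Las Vegas algorithm outputs straight-line programs for a Fourier transform on $\kk[G]$ and for its inverse. Its expected running time and the lengths of the programs are at most
$$|G|^{o(1)}D_\tau(G)\le|G|^{\tau/2+o(1)}.$$
\end{theorem}

One run of the first program on a group element gives its matrix in every irreducible representation. With the recent bound $\omega\le9/4$ \cite{OpenAI}, the time is $O(|G|^{9/8+\varepsilon})$ over $\C$, and over admissible finite fields whose characteristic is large in terms of $\varepsilon$. Within the same time one can convolve two functions on $G$ or, over $\C$, list the eigenvalues of any Cayley graph of $G$.

For a complete set $R$ of inequivalent irreducible complex matrix representations, let $L(R)$ be the length of a shortest linear program for the corresponding transform.

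\begin{theorem}\label{tight}
Let $G\ne1$ be a finite group.
\begin{itemize}
\item[(i)] Every $R$ satisfies $L(R)\le|G|^{o(1)}D_\omega(G)$.
\item[(ii)] For all choices of bases outside a proper algebraic subset, and so for almost all orthonormal bases, $L(R)\ge D_\omega(G)/56$.
\item[(iii)] The arithmetic complexity of convolution on $G$ lies between $D_\omega(G)/2$ and $|G|^{o(1)}D_\omega(G)$.
\end{itemize}
\end{theorem}

The lower bound in (iii) is known \cite{Schonhage,CU}. The upper bounds can be polynomially smaller than $|G|^{\omega/2}$ if $\omega>2$. For $SL_2(q)$, for instance, $D_\omega$ has order $q^{\omega+1}$ and $|G|^{\omega/2}$ has order $q^{3\omega/2}$.

The last theorem addresses the conjecture itself. Let $M(m)$ be the least number of additions, subtractions and multiplications that multiply two complex $m\times m$ matrices, and put $\mu(x)=\max_{m\le x}M(m)/m^2$.

\begin{theorem}\label{polylog}
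For every finite group $G\neq1$ and every $R$,
$$L(R)=O\bigl(\mu(\sqrt{|G|})\,|G|\log^4|G|\bigr).$$
\end{theorem}

So the conjecture is true if $M(m)=O(m^2\log^cm)$ for some $c$. We do not prove it unconditionally. It allows the bases to be chosen, and Theorem~\ref{tight}(ii) shows that a proof must either exploit that freedom or establish $\omega=2$.

Our algorithm has two reduction steps. The first is Clifford theory, whose use in fast transforms goes back to \cite{Beth,Rockmore}. The second uses two subgroups with few double cosets. Double cosets appear in \cite{MRdc}, and transforms over a product of two subgroups are the main tool of \cite{HU}, in both cases with the representations given. The new observation is that transforms on the two subgroups already display the matrices of all bimodule endomorphisms of the group algebra, in blocks of size about $\sqrt{|G|}$. Splitting these blocks with random elements, in the manner of \cite{Dixon,EG}, produces the matrix coefficients of $G$ up to scalars, and one element of rank one fixes the scalars. Like \cite{Umans}, we use the classification of finite simple groups.

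Section~\ref{prelim} sets up twisted group algebras, the model of computation and a way of naming idempotents. Section~\ref{approach} proves the two reductions. Section~\ref{results} applies them to prove Theorems~\ref{main}--\ref{polylog}, and ends with a lower bound for all semisimple algebras. Section~\ref{conclusion} lists open questions. The appendices contain the supporting lemmas on groups and on idempotents.

\section{Background}\label{prelim}

\subsection{The Fourier transform of a twisted group algebra}
Throughout, $n=|G|$, logarithms have base $2$, and $\Ot$ hides powers of $\log 2n$. The recursion forces us to work with a class of algebras slightly larger than group algebras.

\begin{definition}
A \textbf{twisted group algebra} of $G$ is an associative $\kk$-algebra $A$ with a basis $\{a_g\}_{g\in G}$ such that $a_1=1$ and $a_ga_h\in\kk^\times a_{gh}$. For $H\le G$, let $A_H$ be the span of the $a_h$ with $h\in H$. We call $A$ \textbf{fully split} if every $A_H$ is a direct sum of full matrix algebras over $\kk$. A \textbf{Fourier transform} on $A$ is an algebra isomorphism
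$$F\colon A\to\bigoplus_\rho M_{d_\rho}(\kk),\qquad F(f)=(\rho(f))_\rho .$$
\end{definition}

Over an admissible field, $\kk[G]$ is fully split by the theorems of Maschke and Brauer. The field is also admissible for every subgroup and quotient of $G$. From now on $A$ is a fully split twisted group algebra of $G$, and $D(A)=\sum_\rho d_\rho^{\,\tau}$.

\begin{lemma}\label{monotone}
For $H\le G$ we have $[G:H]\,D(A_H)\le D(A)$. In particular $n\le D(A)$.
\end{lemma}

\begin{proof}
Let $m_{\rho\sigma}$ be the multiplicity of an irreducible representation $\sigma$ of $A_H$ in $\rho$. Frobenius reciprocity gives $[G:H]d_\sigma=\sum_\rho m_{\rho\sigma}d_\rho$, and $d_\sigma\le d_\rho$ when $m_{\rho\sigma}\ne0$. Hence
$$[G:H]\sum_\sigma d_\sigma^{\,\tau}=\sum_{\rho,\sigma}m_{\rho\sigma}d_\rho d_\sigma^{\,\tau-1}\le\sum_\rho d_\rho^{\,\tau-1}\sum_\sigma m_{\rho\sigma}d_\sigma=D(A).\qedhere$$
\end{proof}

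\subsection{Programs and running times}\label{model}
A \emph{linear program} is a list of steps, each of which forms $\alpha u+\beta v$, where $\alpha,\beta\in\kk$ are constants and $u,v$ are inputs or earlier results. Its length is the number of steps. Up to a constant factor, $L(R)$ is the arithmetic complexity used in \cite{MRW}; see \cite[Theorem~13.1]{BCS}.

Our algorithm writes linear programs. It runs on a random access machine whose unit steps are operations on integers of $O(\log n)$ bits, random choices, arithmetic in $\kk$, comparisons in a fixed total order on $\kk$, and products and comparisons of group elements. Group elements have unique encodings, and we do not charge for reading the generators.

Over $\C$, the roots of a polynomial of degree $m$ are supplied at cost $m$. Over a finite field we use the standard Las Vegas algorithms \cite[Ch.~14]{GG}. Up to logarithmic factors, they factor such a polynomial in time $m^2$, and in time $m$ if it is a product of linear factors. We suppress factors $(\log|\kk|)^{O(1)}$ in running times. Apart from the group operations, our bounds over finite fields then count bit operations.

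We fix a recursive bilinear algorithm for matrix multiplication with exponent $\tau$. All implied constants may depend on it. Inversion of $m\times m$ matrices then costs $O(m^\tau)$, and multiplication by a fixed matrix is a linear program of length $O(m^\tau)$. Every $\tau>\omega$ is attained by an algorithm with rational coefficients \cite[Ch.~15]{BCS}, which therefore works in all large characteristics.

By Lemma~\ref{tables}, we may store $A$ in tables of size $\Ot(n)$ from which any product $a_ga_h$ is read in time $O(\log n)$.

\subsection{Fourier inversion}\label{inversion}
Let $\langle f,f'\rangle$ be the coefficient of $a_1$ in $ff'$. This form is nondegenerate, with a monomial Gram matrix. Taking traces in the regular representation gives
\begin{equation}\label{trace}
\langle f,f'\rangle=\frac1n\sum_\rho d_\rho\Tr\bigl(\rho(f)\rho(f')\bigr).
\end{equation}
So $F^{-1}$ is the transpose of $F$, multiplied on both sides by monomial matrices. Reversing a program of length $T$ for an $n\times n$ matrix gives, in time $O(T+n)$, a program of length $O(T+n)$ for its transpose \cite[Ch.~13]{BCS}. It therefore suffices to construct $F$.

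\subsection{Idempotents and their names}
Let $x$ be an element of a finite-dimensional algebra $C$. Each monic irreducible factor of its minimal polynomial determines an idempotent of $\kk[x]$. We call these the \emph{primary idempotents} of $x$.

\begin{definition}
For a sequence $\mathbf x=(x_1,\dots,x_k)$ in $C$, define a set $\E(\mathbf x)$ of orthogonal idempotents with sum $1$ as follows. Start from $\{1\}$. At stage $j$, replace each current idempotent $e$ by the primary idempotents of $ex_je$ in the algebra $eCe$. The \textbf{name} of a member of $\E(\mathbf x)$ is the list of $k$ irreducible polynomials that led to it.
\end{definition}

Names let us recognize the same idempotent in different modules, because of two properties.
\begin{itemize}
\item[(a)] Under a unital homomorphism or anti-homomorphism, the nonzero images of the members of $\E(\mathbf x)$ are the idempotents of the image sequence, with the same names.
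\item[(b)] If every term of $\mathbf x$ commutes with every term of $\mathbf y$, then $\E(\mathbf x,\mathbf y)$ consists of the nonzero products $ee'$ with $e\in\E(\mathbf x)$ and $e'\in\E(\mathbf y)$. The names are concatenated.
\end{itemize}
Property (a) follows by induction on the stage. For (b), apply (a) to the map $y\mapsto ey$ on the algebra generated by $\mathbf y$.

A \emph{random scalar} is uniform in $\kk$ if $\kk$ is finite, and uniform in $\{1,\dots,200n^3\}$ if $\kk=\C$. A \emph{random element} of an algebra has independent random scalars as its coordinates in some basis. The next lemma is a form of the splitting method of \cite{EG}. It is proved in Appendix~\ref{appB}.

\begin{lemma}\label{split}
\begin{itemize}
\item[]
\item[(i)] Given a sequence $\mathbf x$ of $k$ matrices of size $h\le n^2$, one can find in expected time $\Ot(kh^\tau)$ a basis of $\kk^h$ in which each vector is fixed by a member of $\E(\mathbf x)$, together with the names of these members.
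\item[(ii)] Let $n\ge2$, and let $C$ be a direct sum of full matrix algebras with $\dim C\le n$. If $\mathbf x$ consists of $\lceil2\log n\rceil+10$ independent random elements of $C$, then with probability at least $0.9$ all members of $\E(\mathbf x)$ are primitive.
\end{itemize}
\end{lemma}

\section{The Separation of Idempotents Approach}\label{approach}

\subsection{The normal subgroup step}
The algebra in this step is classical. What needs proof is that a transform on the normal subgroup suffices to compute all the data quickly.

\begin{lemma}\label{normal}
Let $1<N<G$ be a normal subgroup and $Q=G/N$. Suppose that a program of length $T_N$ for a Fourier transform on $A_N$ is given. In time $\Ot(|Q|T_N+D(A))$ one can find fully split twisted group algebras $C_i$ of subgroups of $Q$, with their tables, and a program of length $|Q|T_N+O(D(A))$ for an algebra isomorphism
$$A\longrightarrow\bigoplus_iM_{m_i}(C_i).$$
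\end{lemma}

\begin{proof}
Let $\sigma$ range over the irreducible representations of $A_N$ in the given transform. Write $[X]_\sigma$ for the element of $A_N$ with transform $X$ at $\sigma$ and $0$ elsewhere. For $q\in Q$ choose a basis element $b_q$ of $A$ in the coset $q$, with $b_1=1$. Put $\theta_q(f)=b_qfb_q^{-1}$ for $f\in A_N$. There are a unique $\sigma^q$ and an invertible matrix $v_{\sigma,q}$, unique up to a scalar, such that
$$\sigma(\theta_qf)=v_{\sigma,q}\,\sigma^q(f)\,v_{\sigma,q}^{-1}.$$
The map $\sigma\mapsto\sigma^q$ is a right action of $Q$. We take $v_{\sigma,1}=I$.

\emph{Finding the intertwiners.} Choose distinct nonzero scalars $c_\sigma$. By the inverse transform, compute $f_1,f_2\in A_N$ such that $\sigma(f_1)=c_\sigma E_{11}$ and $\sigma(f_2)=\sum_iE_{i+1,i}$ for all $\sigma$. The matrix $\sigma(\theta_qf_1)$ has trace $c_{\sigma^q}$, which identifies $\sigma^q$. Any nonzero column of it can be taken as the first column of $v_{\sigma,q}$. The other columns are its images under the powers of $\sigma(\theta_qf_2)$, and repeated squaring finds them with $O(\log 2d_\sigma)$ matrix products \cite{KG}. So each $q$ costs $\Ot(T_N+D(A_N))$.

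\emph{The isomorphism.} Put $y_{\sigma,q}=[v_{\sigma,q}^{-1}]_\sigma b_q$. Then
\begin{equation}\label{inter}
y_{\sigma,q}[X]_{\sigma^q}=[X]_\sigma y_{\sigma,q},
\end{equation}
and $y_{\sigma,q}[X]_{\sigma'}=0$ for $\sigma'\ne\sigma^q$. With $\nu=b_qb_{q'}b_{qq'}^{-1}\in A_N$, it follows that
\begin{equation}\label{cocycle}
y_{\sigma,q}\,y_{\sigma^q,q'}=[\gamma]_\sigma\,y_{\sigma,qq'},\qquad
\gamma=v_{\sigma^q,q'}^{-1}\,v_{\sigma,q}^{-1}\,\sigma(\nu)\,v_{\sigma,qq'}.
\end{equation}
By \eqref{inter}, the invertible matrix $\gamma$ commutes with every $X$, so it is a scalar. Hence, for each $Q$-orbit $\mathcal O$, the $y_{\sigma,q}$ with $\sigma\in\mathcal O$ span an algebra $Y_{\mathcal O}$. The rule $[X]_\sigma y_{\sigma,q}\mapsto X\otimes y_{\sigma,q}$ is an isomorphism
$$A\cong\bigoplus_{\mathcal O}M_{d_{\mathcal O}}(\kk)\otimes Y_{\mathcal O},$$
where $d_{\mathcal O}$ is the common degree in $\mathcal O$. It sends $\sum_qf_qb_q$, with $f_q\in A_N$, to $\sum_{\sigma,q}\sigma(f_q)v_{\sigma,q}\otimes y_{\sigma,q}$. This takes $|Q|$ transforms on $A_N$ and $O(|Q|D(A_N))=O(D(A))$ further steps.

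Fix $\sigma_0\in\mathcal O$ with stabilizer $Q_0$. The $y_{\sigma_0,q}$ with $q\in Q_0$ span a twisted group algebra $C_{\mathcal O}$ of $Q_0$. For $\sigma\in\mathcal O$ choose $q_\sigma$ with $\sigma_0^{q_\sigma}=\sigma$. Put $z_\sigma=y_{\sigma_0,q_\sigma}$, and let $z_\sigma^-$ be the multiple of $y_{\sigma,q_\sigma^{-1}}$ with $z_\sigma z_\sigma^-=y_{\sigma_0,1}$. Then $z_\sigma^-z_\sigma=y_{\sigma,1}$, and
$$y_{\sigma,q}\longmapsto E_{\sigma,\sigma^q}\otimes z_\sigma y_{\sigma,q}z_{\sigma^q}^-$$
is an isomorphism $Y_{\mathcal O}\to M_{|\mathcal O|}(C_{\mathcal O})$ with a monomial matrix. Composing the two maps gives the program, with $m_{\mathcal O}=|\mathcal O|d_{\mathcal O}$. If $H/N\le Q_0$, then $M_{d_{\mathcal O}}((C_{\mathcal O})_{H/N})\cong[I]_{\sigma_0}A_H$ is a direct summand of $A_H$. So $C_{\mathcal O}$ is fully split.

\emph{The tables.} For one pair $(q,q')$, formula \eqref{cocycle} gives $\gamma$ for all $\sigma$ at cost $O(T_N+D(A_N))$. We do this for every $q$, but only for the $O(\log n)$ letters $q'$ of the word that Lemma~\ref{tables} provides for $Q$. As in that lemma, associativity then gives any product of basis elements of $Y_{\mathcal O}$ in time $O(\log n)$. So the monomial maps and the tables of all the $C_{\mathcal O}$ are found in further time $\Ot(n)$. Lemma~\ref{monotone} gives the stated total.
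\end{proof}

\subsection{The double coset step}
Let $U\le B<G$, and let $s$ be the number of double cosets $UgB$. Let $\sigma$ and $\beta$ denote irreducible representations of $A_U$ and $A_B$. Write $\sigma\prec\beta$ if $\sigma$ occurs in the restriction of $\beta$.

\begin{definition}
A number $\Delta\le\infty$ is a \textbf{threshold} if
$$\min(d_\sigma d_{\beta'},\,d_\beta d_{\sigma'})\le\Delta\qquad\text{whenever }\sigma\prec\beta\text{ and }\sigma'\prec\beta'.$$
Let $\Lambda$ be the sum of $(d_\sigma d_\beta)^\tau$ over all pairs $(\sigma,\beta)$ with $d_\sigma d_\beta\le\Delta$.
\end{definition}

The threshold allows us to skip large blocks. A matrix coefficient that is expensive to reach with $U$ on the left will be cheap with $U$ on the right.

\begin{lemma}\label{double}
Suppose that $U$, $B$, a threshold $\Delta$, and programs of lengths $T_U,T_B$ for Fourier transforms on $A_U,A_B$ are given. Put
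$$\overline T=s\bigl(|B|T_U+|U|T_B+|U|D(A_B)\bigr)+s^2\Lambda.$$
A Las Vegas algorithm finds a program of length $O(\overline T)$ for a Fourier transform on $A$ in expected time $\Ot(s\overline T)$.
\end{lemma}

\begin{proof}
Note that $n\le s|U||B|\le\overline T$. There are four stages.

\smallskip
I. \emph{Three commuting families of idempotents.}
Compute $\delta\in A_U$ whose transform is diagonal with distinct entries. Then $\E_1=\E(\delta)$ is the set of diagonal matrix units of $A_U$. Let $Z_2$ be the centralizer of $A_U$ in $A_B$, and let $Z_3$ be the centralizer of $A_B$ in $A$. Both are direct sums of full matrix algebras, and Lemma~\ref{groups} gives bases for them. Choose random sequences $\mathbf z$ in $Z_2$ and $\mathbf x$ in $Z_3$ as in Lemma~\ref{split}(ii). Put $\E_2=\E(\mathbf z)$ and $\E_3=\E(\mathbf x)$. We never compute the members of these two sets, only their names.

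The three families commute with each other. Let $\E$ be the set of nonzero products $e_1e_2e_3$ with $e_i\in\E_i$. Its members are orthogonal idempotents with sum $1$, named by triples.

Call the choice \emph{good} if the members of $\E_2$ and $\E_3$ are primitive in $Z_2$ and $Z_3$. This has probability at least $0.8$. In that case every nonzero $e_1e_2$ is primitive in $A_B$. Indeed, the space of $\beta$ is $\bigoplus_\sigma V_\sigma\otimes M_{\sigma\beta}$, where $e_1$ has rank one on a single $V_\sigma$ and $e_2$ has rank one on a single multiplicity space $M_{\sigma\beta}$. In the same way, every member of $\E$ is primitive in $A$.

Transform $\delta$ and $\mathbf z$ on $A_B$, and apply Lemma~\ref{split}(i) to the sequence $(\delta,\mathbf z)$ in each $\beta$. Change to the resulting bases. This lengthens the program for $A_B$ by $O(D(A_B))$. Now each diagonal matrix unit $E$ of $A_B$ satisfies $e_1e_2E=E=Ee_1e_2$ for a pair $(e_1,e_2)$ whose name is known.

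\smallskip
II. \emph{Matrices of bimodule endomorphisms.}
Carry out this stage and the next for both $(H,K)=(U,B)$ and $(H,K)=(B,U)$. The algebra $\Gamma=A_H\otimes A_K^{\mathrm{op}}$ acts on $A$ by left and right multiplication. Let $g_1,\dots,g_s$ represent the double cosets $HgK$. Let $\pi\colon\Gamma^s\to A$ be the $\Gamma$-linear map that sends the $j$th unit vector to $a_{g_j}$.

The map $\pi$ sends each basis vector of $\Gamma^s$ to a nonzero multiple of some $a_g$. Let $\iota(a_g)$ be the average of all scalar multiples of basis vectors that $\pi$ sends to $a_g$. Their number divides $n$, so it is invertible in $\kk$. Multiplication by $a_h\otimes a_k$ carries the terms for $a_g$ bijectively to those for $a_ha_ga_k$. Hence $\iota\colon A\to\Gamma^s$ is $\Gamma$-linear and $\pi\iota=\id$.

The irreducible representations of $\Gamma$ are
$$\kappa(f\otimes f')=\lambda(f)\otimes\lambda'(f')^{T},\qquad d_\kappa=d_\lambda d_{\lambda'},$$
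with $\lambda$ and $\lambda'$ irreducible for $A_H$ and $A_K$. For $v\in\Gamma^s$ let $\widehat v$ be the $d_\kappa\times sd_\kappa$ matrix $(\kappa(v_1)\mid\dots\mid\kappa(v_s))$. Transforming one tensor factor at a time computes $\widehat{\iota f}$ for all $\kappa$ in $O(\overline T)$ steps. Keep only the $\kappa$ with $d_\kappa\le\Delta$.

For a $\Gamma$-endomorphism $\phi$ of $A$, let $[\phi]$ be the square matrix of size $sd_\kappa$ whose $j$th block row is $\widehat{\iota\phi(a_{g_j})}$. By $\Gamma$-linearity,
\begin{equation}\label{endo}
\widehat{\iota\phi\pi v}=\widehat v\,[\phi],\qquad\text{and hence}\qquad
\widehat{\iota\phi f}=\widehat{\iota f}\,[\phi],\qquad[\phi\phi']=[\phi'][\phi].
\end{equation}
So $[\id]$ is idempotent. If $W_\kappa$ is its column space, then $\phi\mapsto[\phi]|_{W_\kappa}$ is a unital anti-homomorphism.

We use the following sequence of endomorphisms, which has $O(\log n)$ terms.
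\begin{itemize}
\item For $(U,B)$: left multiplication by the terms of $\mathbf z$, then left multiplication by those of $\mathbf x$, then right multiplication by those of $\mathbf x$.
\item For $(B,U)$: left multiplication by the terms of $\mathbf x$, then right multiplication by those of $\mathbf z$, then right multiplication by those of $\mathbf x$.
\end{itemize}
These maps are $\Gamma$-linear by the definitions of $Z_2$ and $Z_3$, and in each case the three subsequences commute with each other. Each $\phi(a_{g_j})$ is a translate of a known element. So all the matrices $[\phi]$ are found in time $\Ot(s\overline T)$.

Apply Lemma~\ref{split}(i) to $[\id]$ followed by this sequence, and retain the basis vectors that lie in $W_\kappa$. This takes total time $\Ot(s^3\Lambda)$. Sort the names that occur, and replace them by integers.

\smallskip
III. \emph{Matrix coefficients up to scalars.}
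For a basis vector $w$ of $W_\kappa$ and a row index $(a,b)$, define
$$\ell(f)=\bigl(\widehat{\iota f}\,w\bigr)_{(a,b)}.$$
All these functionals are computed together by a program of length $O(\overline T)$, since the products with the vectors $w$ take $O(s^2d_\kappa^{\,\tau})$ steps for each $\kappa$. They have three properties.

First, $\ell\ne0$. Indeed, $\ell(\pi v)=(\widehat v\,w)_{(a,b)}$ by \eqref{endo}, and $\widehat v$ is arbitrary.

Second, $\ell(f)=\ell(efe')$ for a pair $e=e_1e_2e_3$, $e'=e_1'e_2'e_3'$ in $\E$ whose names are known. We check this for $(U,B)$; the other case is symmetric. The row index gives $\ell(f)=\ell(E_{aa}fE_{bb})$, where $E_{aa}$ and $E_{bb}$ are diagonal matrix units of $A_U$ and $A_B$. By stage I this supplies $e_1$, $e_1'$ and $e_2'$. By properties (a) and (b), the name of $w$ specifies $e_2,e_3,e_3'$ such that $[\phi]w=w$ for $\phi(f)=e_2e_3fe_3'$. Then $\ell\circ\phi=\ell$ by \eqref{endo}.

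Third, the functionals belonging to $\kappa$ separate the points of the $\kappa$-isotypic component of $A$. If they all vanish at $f$, then $\widehat{\iota f}=\widehat{\iota f}\,[\id]=0$ at $\kappa$, and $\iota$ is injective and $\Gamma$-linear.

Pool the functionals from both choices of $(H,K)$, and keep one for each pair $(e,e')$ that occurs. If fewer than $n$ pairs occur, start again.

We claim that $n$ pairs occur when the choice in stage I is good. In that case $A$ is the direct sum of $n$ one-dimensional spaces $eAe'$. Fix one of them. The idempotent $e$ belongs to some $\sigma\prec\beta$, and $e'$ to some $\sigma'\prec\beta'$. So $eAe'$ lies in the isotypic component $(\sigma,\beta')$ for $(U,B)$, and in the component $(\beta,\sigma')$ for $(B,U)$. Since $\Delta$ is a threshold, one of these two was kept. By the third property some functional is nonzero on $eAe'$, and by the second its pair is $(e,e')$.

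Conversely, suppose that $n$ pairs occur. Then $n$ of the summands in $A=\bigoplus eAe'$ are nonzero, so each has dimension one and there are no others. Hence all $e\in\E$ are primitive, and there is a Fourier transform $(\rho)$ on $A$ whose diagonal matrix units they are. Two of them belong to the same $\rho$ exactly when they form a pair. Our program computes
$$\Phi(f)_{ee'}=c_{ee'}\,\rho(f)_{ee'}$$
for some unknown nonzero constants $c_{ee'}$.

\smallskip
IV. \emph{Removing the scalars.}
Choose one index $e_\rho$ in each block. By \eqref{trace}, the functional $\sum_\rho\Phi(\cdot)_{e_\rho e_\rho}$ equals $\langle f_1,\cdot\rangle$, where $f_1$ is a combination of the $e_\rho$ with nonzero coefficients. One run of the transposed program finds $f_1$.

Let $w_1\cdots w_l$ be the word of Lemma~\ref{tables}. With random scalars $t_i$, put
$$y=(1+t_1a_{w_1})\cdots(1+t_la_{w_l}),$$
and let $y'$ be an independent copy. Compute $f_0=yf_1y'$ by $2l$ sparse multiplications. Every $a_g$ is, up to a nonzero scalar, the coefficient of some monomial in the $t_i$ in $y$. So each entry of $\rho(y)$ is a nonzero polynomial of degree at most $2\log n$ in the $t_i$.

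Now $\rho(f_0)=\xi\eta^T$, where $\xi$ is a nonzero multiple of a column of $\rho(y)$ and $\eta^T$ is a row of $\rho(y')$. These vectors have at most $2n$ entries in all. By the Schwartz--Zippel lemma, all of them are nonzero with probability at least $0.9$. We test this by evaluating $\Phi(f_0)$, and choose $y,y'$ again if it fails. Put
$$\Psi(f)_{ee'}=\frac{\Phi(f)_{ee'}}{\Phi(f_0)_{ee'}}=\frac{\rho(f)_{ee'}}{\xi_e\eta_{e'}},
\qquad
F(f)_{ee'}=\frac{\Psi(f)_{ee'}}{\Psi(1)_{e'e'}}=\xi_e^{-1}\rho(f)_{ee'}\,\xi_{e'}.$$
Each block of $F$ is a conjugate of $\rho$ by a diagonal matrix, so $F$ is a Fourier transform. It is obtained from $\Phi$ by $n$ multiplications by known constants. The expected number of restarts is bounded.
\end{proof}

\section{The complexity of Fourier transforms on finite groups}\label{results}

The algorithm for $A$ is as follows. If $G=1$ there is nothing to do. Otherwise, look for a proper nontrivial normal subgroup $N$ by Lemma~\ref{groups}. If there is one, recurse on $A_N$, apply Lemma~\ref{normal}, recurse on each $C_i$, and apply the transform on $C_i$ to each of the $m_i^2$ matrix entries. Groups of prime order are treated in Section~\ref{solv}. For a nonabelian simple group, choose $U$, $B$ and $\Delta$ as in Section~\ref{simple}, recurse on $A_U$ and $A_B$, and apply Lemma~\ref{double}.

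Let $t(G)$ be the supremum of the length of the resulting program divided by $D(A)$, taken over all fully split twisted group algebras $A$ of $G$. Define $t^*(G)$ in the same way from the expected running time.

\subsection{Fourier transforms on solvable groups}\label{solv}

\begin{lemma}\label{reduce}
Let $\mathcal C$ be a class of groups closed under subgroups and quotients. Suppose that $t,t^*\le\lambda$ on its simple members of order at most $n$, where $\lambda\ge1$. Then $t,t^*=\Ot(\lambda)$ on all its members of order at most $n$.
\end{lemma}

\begin{proof}
In Lemma~\ref{normal} we have $D(A)=\sum_im_i^\tau D(C_i)\ge\sum_im_i^2D(C_i)$. Together with Lemma~\ref{monotone}, this gives
\begin{align*}
t(G)&\le t(N)+\max_{H\le Q}t(H)+c,\\
t^*(G)&\le t^*(N)+\max_{H\le Q}t^*(H)+\Ot\bigl(1+t(N)+\max_{H\le Q}t(H)\bigr),
\end{align*}
where $c$ is a constant. Since $\log|G|=\log|N|+\log|Q|$, induction gives $t(G)\le(\lambda+c)(2\log|G|-1)$ for $G\ne1$. The same induction, with $\Ot(\lambda)$ in place of $c$, bounds $t^*$.
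\end{proof}

If $G$ has prime order $p$, then after rescaling the basis $A=\kk[x]/(x^p-\alpha)$. Since $A$ is split and semisimple, $x^p-\alpha$ has $p$ distinct roots in $\kk$. Find them. Evaluation at these roots is a Fourier transform, and fast multipoint evaluation \cite[Ch.~10]{GG} is a linear program for it that can be written in time $\Ot(p)$. Lemma~\ref{reduce} now gives
\begin{equation}\label{solvable}
t(G),\ t^*(G)=\Ot(1)\qquad\text{for solvable }G.
\end{equation}

\subsection{Background: The finite simple groups}
By the classification, all but finitely many nonabelian simple groups are alternating or have the following description \cite{Carter,GLS}. There is a simply connected simple algebraic group of rank $r$ in characteristic $p$, with a Steinberg endomorphism whose group of fixed points $\widetilde G$ is the universal central extension of $G=\widetilde G/Z$. Let $q\ge\sqrt2$ be the absolute value of the eigenvalues of the endomorphism on the character lattice. For Suzuki and Ree groups, $q^2$ is the size of the defining field.
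\begin{itemize}
\item[(L1)] A Sylow $p$-subgroup $\widetilde U$ of $\widetilde G$ has order at least $2^{r^2/4}$. Its normalizer is $\widetilde B=\widetilde U\rtimes\widetilde T$, where $\widetilde T$ is abelian of order prime to $p$. Moreover $Z\le\widetilde T$, $|Z|\le r+1$ and $|\widetilde T|\ge(q-1)^r$.
\item[(L2)] Let $U$ and $B$ be the images of $\widetilde U$ and $\widetilde B$ in $G$. The double cosets $UgB$ are indexed by the Weyl group of $G$, which has order $O(2^rr!)$. One of them has $|U||B|$ elements.
\item[(L3)] The group $\widetilde G$, and hence $G$, has at most $27.2\,q^r$ conjugacy classes \cite[Theorem~1.1]{FG}.
\end{itemize}
Nonisomorphic simple groups have different orders, except for the pairs $\Alt(8)$, $PSL_3(4)$ and $B_r(q)$, $C_r(q)$ \cite{KLST}. So, for large $n$, comparing $n$ with the order formulas reveals whether $G$ is alternating, and if it is not, reveals $p$.

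\subsection{Fourier transforms on simple groups}\label{simple}

\begin{lemma}\label{simplebound}
For simple groups $G$ we have $t(G),t^*(G)\le n^{o(1)}$.
\end{lemma}

\begin{proof}
Groups of prime order were treated above. For the others we use Lemma~\ref{double}, and Lemma~\ref{groups} finds the subgroups in time $\Ot(n)$. By Lemma~\ref{monotone}, the ratio $\overline T/D(A)$ is at most
$$\overline t=\frac{s|U||B|}{n}\bigl(t(U)+t(B)+1\bigr)+s^2\sup_A\frac{\Lambda}{D(A)}.$$
Therefore
\begin{equation}\label{rec}
t(G)=O(\overline t\,),\qquad t^*(G)\le t^*(U)+t^*(B)+\Ot(s\overline t\,).
\end{equation}
For any fixed finite list of groups we may take $U=B=1$ and $\Delta=1$, at bounded cost.

\emph{Alternating groups.} For $G=\Alt(m)$ take $U=1$, $B=\Alt(m-1)$ and $\Delta=\infty$. Then $s=m$, $s|U||B|=n$ and $\Lambda=D(A_B)\le D(A)$. So $\overline t\le t(B)+1+m^2$. By \eqref{rec} and induction, $t$ and $t^*$ are at most $c^m$ for a constant $c$. This is $n^{o(1)}$, since $n=m!/2$.

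\emph{Groups of Lie type.} Take $U$ and $B$ as in (L2). We claim that $\Delta=|U|$ is a threshold.

Extend scalars to the algebraic closure $\overline\kk$, which does not change the degrees. The nonzero multiples of the $a_g$ form a central extension of $G$, so $\widetilde G$ maps into it over $G$. This gives a surjection $\overline\kk[\widetilde B]\to A_B\otimes\overline\kk$ and an isomorphism $\overline\kk[\widetilde U]\to A_U\otimes\overline\kk$. The groups $\widetilde G$ and $G$ have the same prime divisors, so ordinary character theory applies.

Let $\sigma\prec\beta$, and let $o$ be the size of the $\widetilde B$-orbit of $\sigma$. Since $|\widetilde U|$ and $|\widetilde T|$ are coprime, $\sigma$ extends to its inertia group. Since $\widetilde T$ is abelian, the theorems of Gallagher and Clifford then give $d_\beta=o\,d_\sigma$; see \cite[6.11, 6.17, 8.16]{Isaacs}. The orbit consists of $o$ inequivalent representations of $U$ of degree $d_\sigma$. Hence
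$$d_\sigma d_\beta=o\,d_\sigma^2\le|U|.$$
If also $\sigma'\prec\beta'$, then $(d_\sigma d_{\beta'})(d_\beta d_{\sigma'})\le|U|^2$. This proves the claim.

By (L2) we have $|U||B|\le n$, and so
$$\Lambda\le|U|^{\tau-2}\sum_{\sigma,\beta}d_\sigma^2d_\beta^2\le n\,|U|^{\tau-2}.$$
Let $h$ be the number of irreducible representations of $A$. It equals the dimension of the center of $A$, so it is at most the number of conjugacy classes of $G$. By (L1)--(L3), there is an absolute constant $c\ge1$ with
$$\frac nh\ge\frac{|U|^2(q-1)^r}{27.2\,(r+1)\,q^r}\ge\frac{|U|^2}{c^r}.$$
Convexity gives $D(A)\ge n(n/h)^{(\tau-2)/2}$, and therefore $\Lambda/D(A)\le c^r$.

The groups $U$ and $B$ are solvable, so \eqref{solvable} yields $\overline t=\Ot(s^2c^r)$. Finally $r=O(\sqrt{\log n})$ by (L1), so $s$ and $c^r$ are both $n^{o(1)}$. The lemma follows from \eqref{rec}.
\end{proof}

\subsection{Fourier transforms on arbitrary groups}

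\begin{proof}[Proof of Theorem~\ref{main}]
List $G$ and build the tables of $\kk[G]$ by Lemmas~\ref{groups} and~\ref{tables}. Lemmas~\ref{reduce} and~\ref{simplebound} give $t(G),t^*(G)\le n^{o(1)}$. The inverse transform comes from Section~\ref{inversion}. The output is always correct, because each random choice in Lemma~\ref{double} is accepted only after a test that guarantees correctness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tight}(i) and (iii)]
Any $R$ differs from the set just constructed by changes of basis, which cost $O(D_\tau(G))$. Convolution takes three transforms and one matrix product for each $\rho$. Since $D_\tau(G)\le n^{(\tau-\omega)/2}D_\omega(G)$ and $\tau>\omega$ is arbitrary, both upper bounds follow.

For the lower bound we use Sch\"onhage's asymptotic sum inequality \cite{Schonhage}, \cite[15.11]{BCS}:
\begin{equation}\label{asi}
\text{multiplication in }\textstyle\bigoplus_iM_{m_i}(\C)\text{ has tensor rank at least }\sum_im_i^\omega.
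\end{equation}
The arithmetic complexity of a bilinear map is at least half its rank \cite[Ch.~14]{BCS}.
\end{proof}

\subsection{Transforms with logarithmic overhead}
When the representations are given, the second reduction can be replaced by the double subgroup reduction of \cite{HU}. We change it in one respect: each coset of the larger subgroup is transformed only once. The overheads at successive levels then add, where before they multiplied.

\begin{proof}[Proof of Theorem~\ref{polylog}]
Fix $n$ and put $\mu=\mu(\sqrt n)$. For a group $G$ of order at most $n$, let $\vartheta(G)$ be the supremum of $L(R)/|G|$ over all complex twisted group algebras of $G$ and all $R$. Multiplication by a fixed $m\times m$ matrix has a linear program of length at most $M(m)$, obtained by keeping the linear part of every intermediate result. So a change of bases costs $O(\mu|G|)$, and the program of Lemma~\ref{normal} gives
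\begin{equation}\label{thetarec}
\vartheta(G)\le\vartheta(N)+\max_{H\le G/N}\vartheta(H)+O(\mu).
\end{equation}
For groups of prime order $p$ we have $\vartheta=O(\log p)$ \cite[Ch.~13]{BCS}. The induction in Lemma~\ref{reduce} then gives $\vartheta=O(\mu\log n)$ for $p$-groups.

Let $G$ be nonabelian and simple. It has a $p$-subgroup $H$ and a proper subgroup $K$ such that $H\cap K=1$ and $|G|/(|H||K|)=O(\log n)$. For $\Alt(m)$ take $H=1$ and $K=\Alt(m-1)$. For a group of Lie type, take a proper parabolic subgroup $K$ whose Weyl group has index $O(r)$ in that of $G$, and let $H$ be the unipotent radical of an opposite parabolic subgroup. Then $G/K$ consists of $O(r)$ Bruhat cells, the largest of which has $|H|$ points. For the finitely many other groups take $H=K=1$.

A random choice shows that $O(\log^2n)$ translates $g_jHK$ cover $G$. Assign each coset $gK$ to one translate that contains it. After rescaling coordinates, an input has the form
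$$f=\sum_ja_{g_j}\,(v_j\cdot1),\qquad v_j=\sum_{h\in H}a_h\otimes f_{j,h}\in\Gamma=A_H\otimes A_K^{\mathrm{op}},$$
where only $[G:K]$ of the $f_{j,h}$ are not identically zero. Transform those on $A_K$, at total cost $|G|\vartheta(K)$. For each $j$, a further $|K|$ transforms on $A_H$ give all the matrices $\kappa(v_j)$, at cost at most $|G|\vartheta(H)$.

Write the matrices $\rho(\cdot)$ with an $A_H$-adapted basis for the rows and an $A_K$-adapted basis for the columns. This identifies the $\Gamma$-module $A$ with $\bigoplus_\kappa\C^{d_\kappa\times c_\kappa}$, where $\Gamma$ acts on the left through $\kappa$ and $\sum_\kappa d_\kappa c_\kappa=|G|$. So $v_j\cdot1$ is obtained by multiplying each $\kappa(v_j)$ by a fixed matrix. Since $d_\kappa\le\sqrt n$, the cost is at most
$$\sum_\kappa\lceil c_\kappa/d_\kappa\rceil M(d_\kappa)\le\mu\bigl(|G|+|H||K|\bigr)\le2\mu|G|.$$
Two more products for each $\rho$ restore the given bases and multiply by $\rho(a_{g_j})$. Summing over $j$, we obtain
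$$\vartheta(G)\le\vartheta(K)+O(\log^2n)\bigl(\vartheta(H)+\mu\bigr)=\vartheta(K)+O(\mu\log^3n).$$
With \eqref{thetarec}, induction on $|G|$ gives $\vartheta(G)\le c\,\mu\,(2\log|G|-1)\log^3n$ for a constant $c$ and all $G\ne1$.
\end{proof}

\subsection{General Result}
The lower bound needs no group structure. Its proof differentiates a family of programs with respect to their constants, a familiar device in algebraic complexity.

\begin{theorem}[cf. Theorem~\ref{tight}(ii)]\label{lower}
Let $A$ be a complex semisimple algebra with any basis, and let $F$ be a Fourier transform on $A$. For all $P$ outside a proper algebraic subset of $\prod_\rho GL_{d_\rho}(\C)$, every linear program for $f\mapsto PF(f)P^{-1}$ has length at least $\frac12\sum_\rho\lfloor d_\rho/2\rfloor^\omega$.
\end{theorem}

\begin{proof}
Suppose that the $P$ admitting a program of length at most $L$ are Zariski dense. It suffices to show that $2L\ge\sum_\rho\lfloor d_\rho/2\rfloor^\omega$.

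There are finitely many wirings of length at most $L$, so one wiring serves a dense set of $P$. Let $S(c)$ be the linear map that it computes with constants $c\in\C^{2L}$. Each partial derivative $\partial_jS(c)$ has rank at most one. It is the product of the linear form that $c_j$ multiplies and the vector recording how that step affects the outputs.

Some irreducible component of the variety
$$\{(c,P):S(c)f=PF(f)P^{-1}\text{ for all }f\}$$
projects dominantly to the $P$ coordinate. By generic smoothness, it has a smooth point $(c,P)$ at which the projection has surjective differential. So there are linear forms $\lambda_j$ on $\bigoplus_\rho M_{d_\rho}(\C)$ such that $((\lambda_j(Y))_j,YP)$ is a tangent vector for every $Y$. Differentiating the defining equation gives
$$\sum_{j=1}^{2L}\lambda_j(Y)\,\partial_jS(c)f=YX-XY,\qquad X=PF(f)P^{-1}.$$
The map $f\mapsto X$ is a linear bijection. So the commutator on $\bigoplus_\rho M_{d_\rho}(\C)$ has tensor rank at most $2L$.

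In each summand take two disjoint sets of $\lfloor d_\rho/2\rfloor$ indices. Restrict $Y$ to the $(1,1)$ block and $X$ to the $(1,2)$ block. The commutator then becomes the product of these two blocks, and \eqref{asi} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tight}(ii)]
For $d\ge2$ we have $\lfloor d/2\rfloor^\omega\ge d^{\,\omega}/27$. So Theorem~\ref{lower} gives $\sum_{d_\rho\ge2}d_\rho^{\,\omega}\le54L(R)$. The trivial representation depends on all $n$ inputs, so $L(R)\ge n-1\ge n/2$. There are at most $n$ representations of degree one, and hence $D_\omega(G)\le56L(R)$. A proper algebraic subset of $\prod_\rho GL_{d_\rho}(\C)$ meets the product of the unitary groups in a set of Haar measure zero.
\end{proof}

The group of affine maps of $\mathbb F_q$ has order $q(q-1)$ and an irreducible representation of degree $q-1$. So the exponent $\omega/2$ in \cite{Umans} is optimal for arbitrary bases. Theorem~\ref{lower} also applies to the algebras of \cite{MRW}. Unless $\omega=2$, the quasi-linear bounds stated there for adapted bases fail for generic ones.

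\section{Further Directions}\label{conclusion}

We have shown that the representations of any finite group can be constructed in essentially the time needed to multiply two elements of its group algebra. We have also determined that time, and the cost of the transform in generic bases, up to a factor $|G|^{o(1)}$.

The main open problem remains the unconditional $O(|G|\log^c|G|)$ conjecture in well-chosen bases. By Theorem~\ref{polylog}, a counterexample would rule out quasi-linear matrix multiplication.

Several questions concern the construction itself. Over $\C$ we have used exact arithmetic, and we have not analyzed a floating-point version. It would also be good to remove the randomness, and to treat fields whose characteristic divides $|G|$, where the averaging that defines $\iota$ fails. Finally, the double coset step needs little more than a small set of bimodule generators, a two-sided analogue of the factor sets of \cite{MRW}, together with a supply of random centralizing elements. It may therefore extend to other towers of semisimple algebras.

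\appendix

\section{Group-Theoretic Lemmas}\label{appA}

The first lemma uses the cube-doubling argument of Babai and Szemer\'edi \cite{BS}.

\begin{lemma}\label{tables}
Suppose that $G$ is listed and that products $a_ga_h$ can be evaluated. With $\Ot(n)$ evaluations and further time $\Ot(n)$, one can find a word $w_1\cdots w_l$ in $G$ with $l\le2\log n$, an expression of every $g\in G$ as the product of a subword, and the table of all $a_ga_{w_i}$. From these data any product $a_ga_h$ is found in time $O(\log n)$.
\end{lemma}

\begin{proof}
Inverses can be found by powering. Suppose that the set $X$ of subword products of $g_1\cdots g_j$ has $2^j$ elements. The set $X^{-1}X$ consists of the subword products of $g_j^{-1}\cdots g_1^{-1}g_1\cdots g_j$. It is computed, with a subword for each member, in $2j$ passes through $G$. If some $g$ lies outside it, then $Xg\cap X=\emptyset$, and we put $g_{j+1}=g$. Starting from $j=0$, the process stops with $j\le\log n$ and $X^{-1}X=G$.

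To evaluate $a_ga_h$, multiply both $1$ and $a_g$ successively by the letters of the subword for $h$. The results are $\alpha a_h$ and $\alpha'a_{gh}$ for known nonzero scalars, and $a_ga_h=(\alpha'/\alpha)a_{gh}$.
\end{proof}

\begin{lemma}\label{groups}
Each of the following can be found in time $\Ot(n)$.
\begin{itemize}
\item[(i)] The subgroup generated by a given set; cosets, double cosets and conjugacy classes; a basis of the centralizer of $A_H$ in $A_K$, for $H\le K\le G$.
\item[(ii)] A proper nontrivial normal subgroup of $G\neq1$, or the fact that $G$ is simple.
\item[(iii)] A Sylow $p$-subgroup and its normalizer.
\item[(iv)] A subgroup isomorphic to $\Alt(m-1)$, if $G\cong\Alt(m)$ and $m$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Adjoin the given elements one at a time, skipping those already generated, and list each new subgroup by breadth-first search. There are at most $\log n$ enlargements, so we also obtain at most $\log n$ generators. Cosets, double cosets and classes are orbits under such generators. Conjugation by the $a_h$ is a monomial action of $H$ on $A_K$. Each orbit in $K$ supports at most one invariant vector up to scalars, and we find it by propagating a coefficient along the generators and testing consistency.

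(ii) We use the blind descent of Babai and Beals \cite{BB}. Start with any $h\ne1$, and go through the nontrivial conjugacy classes. Scan the current class for an element $c$ with $[h,c]\ne1$, and replace $h$ by $[h,c]$. This element lies in the normal closures of both $h$ and $c$.

If there is no such $c$, stop and compute the subgroup generated by the class. If it is proper, we are done. Otherwise $h$ is central. A power of $h$ of prime order then generates a normal subgroup, which is proper unless $G$ has prime order.

If all the classes are passed, then $h$ lies in every nontrivial normal subgroup. Its normal closure is then proper unless $G$ is simple. The scans examine at most $n$ elements in total.

(iii) The normalizer of a listed subgroup is found by conjugating its generators by every element of $G$. If a $p$-subgroup $P$ is not a Sylow subgroup, its normalizer contains some $g\notin P$ with $g^p\in P$. Adjoin $g$ and repeat, at most $\log n$ times.

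(iv) For large $m$, the $3$-cycles form the unique smallest nontrivial class, which has $O(m^3)$ elements. One of them generates $\Alt(3)$. For $j\ge3$, the alternating group on $j$ points and one more $3$-cycle generate $\Alt(j)$, $\Alt(j+1)$, $\Alt(j+2)$ or $\Alt(j)\times\Alt(3)$. These groups have different orders. So trying all the $3$-cycles takes us from $\Alt(j)$ to $\Alt(j+1)$. This uses (i) a total of $O(m^4)$ times, and $m=O(\log n)$.
\end{proof}

\section{Idempotent Splitting Lemmas}\label{appB}

\begin{proof}[Proof of Lemma~\ref{split}(i)]
The Frobenius normal form of an $h\times h$ matrix, together with a transformation matrix, can be computed in time $\Ot(h^\tau)$ \cite{Storjohann}. Factor the polynomial $g$ of each companion block $\kk[t]/(g)$. If a power $u$ of an irreducible polynomial divides $g$ exactly, then the polynomials $t^ig/u$ with $i<\deg u$ form a basis of the corresponding primary component. So a basis adapted to the primary idempotents of one matrix is found in time $\Ot(h^\tau)$.

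At stage $j$, write $x_j$ in the current basis and apply this procedure to each diagonal block $ex_je$. The block sizes sum to $h$, so each stage costs $\Ot(h^\tau)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{split}(ii)]
Let $V$ be the sum of the simple $C$-modules, each taken once, so that $\dim V\le n$. Call stage $j$ \emph{regular} if $\sum_eex_je$ has a squarefree characteristic polynomial on $V$, where $e$ runs over the current idempotents.

The algebra $\bigoplus_eeCe$ contains an element with distinct eigenvalues on $V$. So the discriminant is a nonzero polynomial of degree at most $n^2$ in the coordinates of $x_j$. Whatever happened earlier, a stage is therefore irregular with probability at most $1/(200n)$. The number $k$ of stages is at most $7n$, so all of them are regular with probability at least $0.965$. Over $\C$, a regular first stage already produces primitive idempotents.

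Now let $\kk$ be finite, of size $b$. After a regular stage, each idempotent $e$ lies in one simple summand of $C$. Its rank $m(e)$ on $V$ is the degree of its last polynomial. Put
$$\Theta=\sum_em(e)\bigl(m(e)-1\bigr)\le n.$$
The idempotents are all primitive exactly when $\Theta=0$.

At the next stage, $ex_je$ is a uniformly random matrix of size $m=m(e)$. The matrices with a given squarefree characteristic polynomial $g$ form one conjugacy class. Its centralizer in $GL_m(\kk)$ is $(\kk[t]/(g))^\times$, of order at least $(b-1)^m$. So $g$ occurs with probability at most $(b-1)^{-m}\le\frac43b^{-m}$. There are at most $b^m/i$ pairs consisting of a monic polynomial of degree $m$ and a monic irreducible factor of degree $i$. Counting the new value of $\Theta$ as zero when the stage is irregular, the expected contribution of $e$ to it is at most
$$\frac43\sum_{i=1}^m\frac{i(i-1)}{i}=\frac23\,m(m-1).$$
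Hence the probability that all $k$ stages are regular and that $\Theta\ne0$ at the end is at most $(2/3)^{k-1}n\le(2/3)^9<0.03$. The two failure probabilities add to less than $0.1$.
\end{proof}

\end{document}
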